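\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\kato}{\mathrm k}
\newcommand{\dist}{\mathsf d}
\newcommand{\di}{\,\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\bq}{\bar q}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dive}{div}

\title[Bi-Lipschitz regularity of Kato limits]{Bi-Lipschitz regularity of non-collapsed Kato limit spaces and of their singular strata}
\author{Claude}
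\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a non-collapsed limit of closed Riemannian manifolds with a uniform Kato bound on the Ricci curvature has $(1+\eps)$-bi-Lipschitz Euclidean charts around all its regular points. We also show that the set of points at which every tangent cone has a Euclidean factor of dimension exactly $k$ is a countable union of sets $(1+\eps)$-bi-Lipschitz to subsets of $\R^k$, with no exceptional null set, and that all the singular strata are rectifiable. No Dini condition on the Kato bound is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Lipschitz geometry of limits of Riemannian manifolds whose Ricci curvature is bounded from below in the sense of Kato. The structure theory of these spaces was developed by Carron, Mondello and Tewodrose in \cite{CMT1,CMT2,CMT3}.

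Let $(M^n,g)$ be a closed manifold of dimension $n\ge2$, with volume measure $\nu$ and heat kernel $H$. Write $\Ric_-$ for the negative part of the lowest eigenvalue of the Ricci tensor, and set
\[
\kato_t(M):=\sup_{x\in M}\int_0^t\int_M H(s,x,y)\Ric_-(y)\di\nu(y)\di s .
\]
Fix a non-decreasing function $f:(0,T]\to[0,\frac1{16n}]$ which tends to $0$ at $0$. A \emph{non-collapsed Kato limit} is a pointed measured Gromov--Hausdorff limit $(X,\dist,\mu,o)$ of closed manifolds $(M_j^n,g_j,\nu_j,o_j)$ such that
\begin{equation}\tag{K}\label{K}
\kato_t(M_j)\le f(t)\quad\text{for all }t\in(0,T],\qquad \inf_j\nu_j(B_{\sqrt T}(o_j))>0 .
\end{equation}
This class contains the non-collapsed limits of closed manifolds with a lower Ricci bound, and those obtained under suitable $L^p$ bounds on $\Ric_-$ with $p>n/2$, see \cite{RS}.

Our first result gives bi-Lipschitz charts on balls of almost Euclidean volume. Here $\omega_n$ is the volume of the unit ball of $\R^n$.

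\begin{theorem}\label{th:chart}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ such that, if $(M^n,g)$ is closed and
\[
\kato_{r^2}(M)\le\delta,\qquad \nu(B_r(x))\ge(1-\delta)\,\omega_nr^n,
\]
then there is a $(1+\eps)$-bi-Lipschitz embedding $\Phi:B_{\delta r}(x)\to\R^n$ whose image contains the ball of radius $\delta r/(1+\eps)$ around $\Phi(x)$.
\end{theorem}

A point of $X$ is \emph{regular} if $\R^n$ is one of its tangent cones.

\begin{theorem}\label{th:reg}
Let $X$ be a non-collapsed Kato limit and $\eps>0$. Every regular point of $X$ has an open neighbourhood which is $(1+\eps)$-bi-Lipschitz homeomorphic to a Euclidean ball. In particular, the regular set is contained in an open Lipschitz manifold.
\end{theorem}

For Ricci limits, Cheeger and Colding \cite{CC} constructed bi-H\"older charts and conjectured that bi-Lipschitz ones exist. Bi-H\"older charts on Kato limits were obtained in \cite[Theorem 1.2]{CMT2} when $\int_0^T\sqrt{f(t)}\di t/t<\infty$, and in \cite{CMT3} when $\int_0^Tf(t)\di t/t<\infty$. The recent preprint \cite{O} settles the conjecture for non-collapsed $\RCD(K,n)$ spaces, with a bi-Lipschitz constant depending on $n$. That result does not cover Kato limits. They can be branching \cite{CMT4}, and the change of metric of \cite{CMT3} turns them into $\RCD(K,N)$ spaces with $N>n$ when $n\ge3$. We make no use of \cite{O}.

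Our second result concerns singular points. For $1\le k\le n$, let $\cS^k$ be the set of points of $X$ at which no tangent cone splits off $\R^{k+1}$. Let $X_k\subset\cS^k$ consist of the points at which, in addition, every tangent cone splits off $\R^k$.

\begin{theorem}\label{th:strata}
Let $X$ be a non-collapsed Kato limit, $1\le k\le n$ and $\eps>0$.
\begin{enumerate}[(i)]
\item $X_k$ is a countable union of sets, each of which is $(1+\eps)$-bi-Lipschitz to a subset of $\R^k$.
\item $\cH^k(\cS^k\setminus X_k)=0$.
\end{enumerate}
In particular, $\cS^k$ is countably $k$-rectifiable.
\end{theorem}

For Ricci limits, (ii) and the rectifiability of $\cS^k$ are due to Cheeger, Jiang and Naber \cite{CJN}. Their charts are harmonic, and are bi-Lipschitz only after a set of small measure has been discarded. Nothing is discarded in (i), nor in its quantitative version, Theorem \ref{th:key}. As far as we know, for $k<n$ these two statements are new even for limits of Einstein manifolds.

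The proofs rest on a family of approximate squared distance functions. Fix
\[
m:=2n,\qquad \alpha:=m-1,\qquad \kappa:=4m-2n,
\]
and set, with $\Delta=\dive\nabla$,
\[
\cF(q):=q\Delta q-m|\nabla q|^2+\kappa q .
\]
On a cone with radial function $\rho$, the function $q=\rho^2+t$ solves $\cF(q)=4mt$. On a manifold, we consider the functions $q$ which resemble this model and for which $\cF(q)$ lies in a fixed $(k+1)$-dimensional space of harmonic functions. We call them \emph{bubbles}. The bubbles of given width $\sqrt t$ form a $k$-dimensional manifold, which carries an $L^2$ metric.

We move between different widths by projecting the Hamilton--Jacobi vector field $q+t-\frac14|\nabla q|^2$ onto these manifolds. The main point is that the distortion of this flow is controlled \emph{linearly} by a weighted $L^1$ norm of $\Delta q-2n$, and not by the square root of such a quantity. Bochner's formula bounds the positive part of $\Delta q-2n$ by the Kato constant, and its mean value is essentially the derivative of an almost constant functional. The distortion is therefore summable over all scales, along every trajectory.

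The equation $\cF(q)=4mt$ is that of the optimal functions in the Gagliardo--Nirenberg inequalities of Del Pino and Dolbeault \cite{DD}, and bubbles are built by a Lyapunov--Schmidt reduction as in \cite{FW}. Our monotonicity formula is in the spirit of Colding's formulas for the Green function \cite{C12}. Lemma \ref{lem:growth} is a form of the transformation theorems of \cite{CJN,CMT2}, and the covering argument for Theorem \ref{th:strata}(ii) follows ideas of \cite{CJN}.

\section{Preliminaries}

Integrals are taken with respect to the reference measure unless stated otherwise. For a metric measure space $(X,\dist,\mu)$ we write $X_{x,r}:=(X,r^{-1}\dist,r^{-n}\mu,x)$. We fix a distance $\mathbf D$ inducing pointed measured Gromov--Hausdorff convergence.

\subsection{Analysis under a Kato bound}
The quantity $\kato_t$ is subadditive in $t$ and invariant under parabolic rescaling. Assume that $\kato_T(M)\le\frac1{16n}$. By \cite[Section 2.2]{CMT2}, balls of radius at most $\sqrt T$ satisfy the doubling and Poincar\'e inequalities. The Gaussian and Li--Yau estimates stated there give, for $t<T$ and $H=H(t,x,\cdot)$,
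\begin{equation}\label{eq:gauss}
H\ge\frac{C^{-1}e^{-C\dist(x,\cdot)^2/t}}{\nu(B_{\sqrt t}(x))},\qquad
H+t\,\frac{|\nabla H|^2}{H}\le\frac{Ce^{-\dist(x,\cdot)^2/5t}}{\nu(B_{\sqrt t}(x))},
\end{equation}
with $C=C(n)$. Using the lower bound for $t\in[r^2/2,r^2]$, we see that $\varrho(x,r):=r^2\fint_{B_r(x)}\Ric_-$ satisfies
\begin{equation}\label{eq:katosum}
\sup_{r\le\sqrt T}\varrho(x,r)+\int_0^{\sqrt T}\varrho(x,r)\frac{\di r}r\le C\,\kato_T(M).
\end{equation}

By \cite[Theorem A]{CMT3}, there is a function $0\le b\le C\kato_T$ such that $(M,e^{2b}g,e^{2b}\nu)$ is an $\RCD(-C\kato_T/T,\,n+C\kato_T)$ space. Its Laplacian is $e^{-2b}\Delta$. Hence the following facts, known for $\RCD$ spaces \cite{MN,J}, hold on $M$ for $r\le\sqrt T$.
\begin{itemize}
\item There is a \emph{good cut-off function} $\chi$ for $B_r(x)$. It takes values in $[0,1]$, equals $1$ on $B_{r/2}(x)$, vanishes outside $B_r(x)$, and $|\nabla\chi|^2+|\Delta\chi|\le Cr^{-2}$.
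\item For any function $u$ on $B_r(x)$,
\begin{equation}\label{eq:grad}
\sup_{B_{r/2}(x)}\big(|u|+r|\nabla u|\big)\le C\Big(\fint_{B_r(x)}u^2\Big)^{1/2}+Cr^2\sup_{B_r(x)}|\Delta u| .
\end{equation}
\end{itemize}
Combined with Moser's Harnack inequality, \eqref{eq:grad} gives
\begin{equation}\label{eq:loggrad}
u>0\ \text{ and }\ |\Delta u|\le Ar^{-2}u\ \text{ on }B_r(x)\quad\Longrightarrow\quad r|\nabla u|(x)\le C(n,A)\,u(x).
\end{equation}

\subsection{Entropy}
Write $H(t,x,\cdot)=(4\pi t)^{-n/2}e^{-\ell}$. The Nash entropy is
\[
\cN(x,t):=\int\ell H-\frac n2 .
\]

\begin{lemma}\label{lem:entropy}
There is $C=C(n)$ such that, if $\kato_T(M)\le\frac1{16n}$ and $0<s\le t\le T/C$, then
\[
\cN(x,t)\le\cN(x,s)+C\kato_{Ct}(M),\qquad
\Big|\cN(x,t)-\log\frac{\nu(B_{\sqrt t}(x))}{t^{n/2}}\Big|\le C .
\]
In particular, $\cN(x,t)\le C\kato_{Ct}(M)$ and $\nu(B_{\sqrt t}(x))\le C(n)\,t^{n/2}$.
\end{lemma}

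\begin{proof}
The second estimate follows from \eqref{eq:gauss} and doubling. Let $\mathcal W:=\partial_t(t\cN)$. By Ni's formula \cite{Ni} and \eqref{eq:gauss},
\[
\partial_t\mathcal W=-2t\int\Big(\Big|\Hess\ell-\frac g{2t}\Big|^2+\Ric(\nabla\ell,\nabla\ell)\Big)H\le C\int\Ric_-H(Ct,x,\cdot).
\]
Thus $\mathcal W(t)\le\mathcal W(s)+C\kato_{Ct}$. The first estimate follows because $\cN(x,t)=\int_0^1\mathcal W(\sigma t)\di\sigma$. For the last assertion, use that $\cN(x,s)\to0$ as $s\to0$.
\end{proof}

\subsection{Limits and cones}
We call $(M_j^n,x_j)$ a \emph{vanishing sequence} if $\kato_1(M_j)\to0$ and $\inf_j\nu_j(B_1(x_j))>0$. By subadditivity, $\kato_t(M_j)\to0$ for every $t$.

\begin{prop}\label{prop:limit}
A vanishing sequence subconverges to an $\RCD(0,n)$ space $(Y,\dist,\mu)$, and the following hold.
\begin{enumerate}[(i)]
\item The Nash entropies converge.
\item If $u_j$ and $\Delta u_j$ are locally uniformly bounded, then along a subsequence $u_j\to u$ locally uniformly and $\Delta u_j\rightharpoonup\Delta u$.
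\item On any ball, a harmonic function on $Y$ is the limit, uniformly and in energy, of harmonic functions on balls of $M_j$.
\item $\mu=\cH^n$.
\end{enumerate}
\end{prop}

The convergence, (ii) and (iii) follow from the change of metric recalled above, from \eqref{eq:grad} and from \cite{GMS,AH}. Item (i) follows from the convergence of heat kernels \cite[Section 2.2]{CMT2} and \eqref{eq:gauss}. We prove (iv) in Appendix \ref{app:vol}.

By a \emph{cone} we mean a metric cone $Y$, pointed at a vertex $p$, such that $(Y,\dist,\cH^n)$ is $\RCD(0,n)$. Its \emph{density} is $\cH^n(B_1(p))/\omega_n$. This number is at most $1$, with equality only for $\R^n$, and the cones of density at least $v>0$ form a compact set \cite{DPG}. If the Nash entropy $\cN(p,\cdot)$ of a limit $Y$ as above is constant, then $Y$ is a cone with vertex $p$, by the rigidity theorem of Kuwada and Li \cite{KL}. Its heat kernel at $p$ is then Gaussian, so that its density is $e^{\cN(p,\cdot)}$.

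The cross-section of a cone is an $\RCD(n-2,n-1)$ space \cite{K1}. Its non-constant eigenfunctions extend to homogeneous harmonic functions on $Y$, of degrees $1\le\gamma_1\le\gamma_2\le\cdots$. These numbers depend continuously on $Y$ \cite{GMS}. Write $Y=\R^l\times Y'$, where $Y'$ contains no line. The homogeneous harmonic functions of degree one are exactly the linear functions on $\R^l$ \cite{K2}, so $\gamma_k=1$ if and only if $l\ge k$. Two distinct vertices lie on a line, so all vertices of $Y$ belong to $\R^l\times\{p'\}$, where $p'$ is the vertex of $Y'$. We define the compact family
\[
\cC_k(\eta,v):=\{\text{cones of density at least }v\text{ with }\gamma_k=1\text{ and }\gamma_{k+1}\ge1+\eta\}.
\]

Let now $X$ be a non-collapsed Kato limit and $x\in X$. Heat kernels converge, so Lemma \ref{lem:entropy} holds on $X$ with $f(Ct)$ in place of $\kato_{Ct}$. Hence $\cN(x,t)$ has a finite limit $\log\vartheta(x)$ as $t\to0$, and $r^{-n}\mu(B_r(x))$ stays bounded away from $0$ and $\infty$. Every limit of $X_{x,r}$ as $r\to0$ is then the limit of a vanishing sequence, and has constant entropy at its base point. Consequently,
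\begin{equation}\label{eq:density}
\text{all tangents at $x$ are cones of density }\vartheta(x)=\lim_{r\to0}\frac{\mu(B_r(x))}{\omega_nr^n}.
\end{equation}

\section{Bubbles}

The three theorems of the introduction will be deduced from the following one.

\begin{theorem}\label{th:key}
Let $1\le k\le n$ and $\eps,\eta,v\in(0,1)$. There is $\delta=\delta(n,\eps,\eta,v)>0$ with the following property. Let $M^n$ be closed with $\kato_1(M)\le\delta$, let $\theta>0$, let $\Sigma\subset M$ have diameter at most $\delta$, and let $r_x\in(0,\delta]$ be given for each $x\in\Sigma$. Assume that for all $x\in\Sigma$ and $r\in[r_x,1]$,
\begin{equation}\label{eq:hyp}
\mathbf D\big(M_{x,r},\cC_k(\eta,v)\big)\le\delta,\qquad\Big|\frac{\nu(B_r(x))}{\omega_nr^n}-\theta\Big|\le\delta .
\end{equation}
Then there is a map $\Phi:\Sigma\to\R^k$ such that for all $x,x'\in\Sigma$,
\[
\big||\Phi(x)-\Phi(x')|-\dist(x,x')\big|\le\eps\,\big(\dist(x,x')+r_x+r_{x'}\big).
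\]
\end{theorem}

The proof occupies this section and the next.

\subsection{Conventions}
It suffices to consider a sequence of such data with $\delta=\delta_j\to0$, and to obtain the conclusion with $\eps=o(1)$. We omit the index $j$. Fix a point $o\in\Sigma$, a smooth domain $\Omega$ with $B_{3/4}(o)\subset\Omega\subset B_1(o)$, and a good cut-off function $\chi$ for $B_{1/2}(o)$. Set $\tau_*:=\sqrt\delta$.

A \emph{frame} is a pair $(x,\tau)$ with $x\in\Sigma$ and $r_x\le\tau\le\tau_*$. When working in a frame, we divide distances by $\tau$, and we divide the functions $q$ and the parameters $t$ below by $\tau^2$. We then set
\[
\bq:=1+\dist(x,\cdot)^2 .
\]
Along any sequence of frames, a subsequence of the rescaled manifolds converges to a cone $Y=\R^k\times Y'$ in $\cC_k(\eta,v)$, whose density is the limit of $\theta$. The boundary $\partial\Omega$ escapes to infinity. By Lemma \ref{lem:entropy}, $\nu(\Omega\cap B_R(x))\le CR^n$ for all $R$. This controls the tails of the weighted integrals that we pass to the limit.

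A statement involving $C$ or $o(1)$ is asserted along \emph{every} sequence of frames and parameters. It is therefore uniform in these choices, and it is enough to check it along a subsequence.

\subsection{Harmonic functions}
Apply Proposition \ref{prop:limit}(iii) to $M_{o,1}$. This gives $k$ harmonic functions on $B_4(o)$ which converge to the coordinates of $\R^k$. Let $\cU$ be the space spanned by these functions and the constants.

\begin{lemma}\label{lem:growth}
For $x\in\Sigma$ and $w\in\cU$, let $A_w(r):=\big(r^{-n}\int_{B_r(x)}|w-w(x)|^2\big)^{1/2}$. For large $j$,
\begin{equation}\label{eq:growth}
A_w(2r)\le2^{1+\eta/2}A_w(r)\qquad\text{for all }r\in[r_x,1].
\end{equation}
In each frame, $\cU$ has a basis $1,U_1,\dots,U_k$ such that $U=(U_1,\dots,U_k)$ vanishes at $x$, converges to orthonormal coordinates on $\R^k$, and satisfies $|U|\le C\bq^{3/4}$ on $\Omega$.
\end{lemma}

\begin{proof}
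If $r$ stays away from $0$ and $w$ is not constant, then $A_w(2r)/A_w(r)\to2$. Hence, if \eqref{eq:growth} fails, there are radii $r\to0$, with $r\ge r_x$, at which equality holds and above which \eqref{eq:growth} is true. Rescale by $r$, and normalize $w$ so that $w(x)=0$ and $A_w(1)=1$. By \eqref{eq:grad}, $w$ subconverges to a harmonic function on a cone of $\cC_k(\eta,v)$, with growth of order at most $1+\eta/2$. Its expansion in homogeneous harmonic functions shows that it is linear. This contradicts $A_w(2)=2^{1+\eta/2}$.

In a frame, choose $U_i\in\cU$ vanishing at $x$ with $\fint_{B_1(x)}U_iU_l=\delta_{il}/(n+2)$. The growth bound follows from \eqref{eq:growth} and \eqref{eq:grad}. The limits are linear by the previous argument, and orthonormal by the normalization.
\end{proof}

\subsection{Approximate bubbles}
The parameters $(c,t)$ will range over
\[
K:=\{(c,t)\in\R^k\times\R:\ |c|\le10,\ \tfrac1{10}\le t\le10\},
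\]
and we write $y:=U-c$. A sequence of positive functions $q\in C^2(\overline\Omega)$ is an \emph{approximate bubble} with parameters $(c,t)$ if $q=\tau^{-2}$ on $\partial\Omega$ and
\begin{equation}\label{eq:approx}
\begin{gathered}
q\ge C^{-1}\bq\quad\text{and}\quad\cF(q)=4mt+o(1)\,\bq\qquad\text{on }\Omega,\\
q=\dist(x,\cdot)^2-2c\cdot U+|c|^2+t+o(1)\qquad\text{on }B_L(x),\text{ for each fixed }L .
\end{gathered}
\end{equation}
Before rescaling, the boundary condition reads $q=1$, so it does not depend on the frame. The last condition says that $q\to\rho^2+t$, where $\rho$ is the distance to the vertex $(c,p')$ of $Y$. In terms of $u:=q^{-\alpha}$, the operator $\cF$ is semilinear:
\begin{equation}\label{eq:semilinear}
-\Delta u+\alpha\kappa\,u^{m/\alpha}=\alpha\,q^{-m-1}\cF(q).
\end{equation}

\begin{lemma}\label{lem:approx}
Approximate bubbles exist for all parameters. If $q$ and $\tilde q$ are two of them with the same parameters, then $\sup_\Omega|q/\tilde q-1|=o(1)$.
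\end{lemma}

\begin{proof}
Choose $p\in M$ converging to $(c,p')$ and set $\hat q:=\dist(p,\cdot)^2+t$. Fix a large $L$ and a Lipschitz function $\xi_L$ of $\dist(p,\cdot)$, with values in $[0,1]$, equal to $1$ on $B_L(p)$ and to $0$ outside $B_{2L}(p)$. Convex minimization and the maximum principle give a positive solution of
\begin{equation}\label{eq:source}
-\Delta u+\alpha\kappa\,u^{m/\alpha}=4m\alpha t\,\xi_L\,\hat q^{-m-1}\ \text{ in }\Omega,\qquad u=\tau^{2\alpha}\ \text{ on }\partial\Omega .
\end{equation}
The function $q:=u^{-1/\alpha}$ satisfies $\cF(q)=4mt\,\xi_L\,(q/\hat q)^{m+1}$.

We first show that $q\ge C^{-1}\hat q$, with $C$ independent of $L$. Let $z\in\Omega$ and $R:=\hat q(z)^{1/2}/2$, so that $\hat q\ge R^2$ on $B_R(z)$. Let $\xi$ be the square of a good cut-off function for $B_R(z)$, and let $z'$ maximize $\xi/q$ over $\overline\Omega$. It suffices to show that $q/\xi\ge C^{-1}R^2$ at $z'$. This is clear if $z'\in\partial\Omega$. If $\cF(q)\ge\kappa q/2$ at $z'$, then $(q/\hat q)^m\ge\kappa/8m$ there, which is enough. In the remaining case, we have $\nabla q=q\nabla\xi/\xi$ and $\Delta q\ge q\Delta\xi/\xi$ at $z'$, so that
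\[
\frac\kappa2\le\kappa-\frac{\cF(q)}q\le\frac q\xi\Big(m\frac{|\nabla\xi|^2}{\xi}-\Delta\xi\Big)\le\frac{C}{R^2}\,\frac q\xi .
\]

By Proposition \ref{prop:limit}(ii), $u$ subconverges to a solution $u_L$ of the equation in \eqref{eq:source} on $Y$, which tends to $0$ at infinity. On $Y$, the function $\hat q^{-\alpha}$ solves this equation with $\xi_L$ replaced by $1$. It is therefore a supersolution, and $(1-CL^{-2})\hat q^{-\alpha}$ is a subsolution for a suitable $C$. By the comparison principle,
\[
(1-CL^{-2})\,\hat q^{-\alpha}\le u_L\le\hat q^{-\alpha}.
\]
Letting $L=L_j$ tend to infinity slowly enough, we get $q/\hat q\to1$ uniformly on $B_{2L}(p)$, and \eqref{eq:approx} follows.

For the second assertion, the ratio $q/\tilde q$ equals $1$ on $\partial\Omega$ and tends to $1$ on each $B_L(x)$. At an interior maximum of this ratio outside $B_L(x)$, with $L$ large, we have $\nabla q/q=\nabla\tilde q/\tilde q$ and $\Delta q/q\le\Delta\tilde q/\tilde q$. Hence
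\[
\frac q{\tilde q}\le\frac{\kappa-\cF(q)/q}{\kappa-\cF(\tilde q)/\tilde q}\le1+CL^{-2}+o(1).
\]
We conclude by exchanging $q$ and $\tilde q$.
\end{proof}

\subsection{The linearized equation}
The linearization of $\cF$ at $q$ is
\[
\cF'\varphi=q\Delta\varphi-2m\langle\nabla q,\nabla\varphi\rangle+(\Delta q+\kappa)\varphi .
\]
On functions vanishing on $\partial\Omega$, it is symmetric with respect to $q^{-2m-1}\nu$. Moreover $\cF'(q\psi)=q\,\mathcal L\psi$, where
\[
\mathcal L\psi:=q\Delta\psi-2\alpha\langle\nabla q,\nabla\psi\rangle+\Big(\frac{2\cF(q)}q-\kappa\Big)\psi .
\]

\begin{lemma}\label{lem:linear}
Let $q$ be an approximate bubble. Let $\zeta:\Omega\to\R^k$ be uniformly bounded and converge locally uniformly to $\zeta_0(\rho)\,y$, where $\zeta_0\ge0$ is continuous and not identically zero. For any $G\in L^\infty(\Omega)$ and $b\in\R^k$, the problem
\[
\mathcal L\psi=G+\beta\cdot\zeta,\qquad\psi|_{\partial\Omega}=0,\qquad\int_\Omega\psi\,y\,q^{-2m}=b
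\]
has a unique solution $(\psi,\beta)$ with $\beta\in\R^k$, and
\[
\|\psi\|_\infty+|\beta|\le C\big(\|G\|_\infty+|b|\big).
\]
If $G=0$, then $|\beta|\le o(1)|b|$.
\end{lemma}

\begin{proof}
Consider solutions with $\|\psi\|_\infty+|\beta|$ bounded and $\|G\|_\infty\to0$. We have
\[
\Delta(u\psi)=\frac uq\big(q\Delta\psi-2\alpha\langle\nabla q,\nabla\psi\rangle\big)+\psi\Delta u .
\]
By the equation and \eqref{eq:semilinear}, the right-hand side can be written without derivatives, and it is locally bounded. Proposition \ref{prop:limit}(ii) shows that $q\psi$ subconverges to a function $\varphi$ on $Y$ with $|\varphi|\le Cq$ and
\begin{equation}\label{eq:model}
q\Delta\varphi-2m\langle\nabla q,\nabla\varphi\rangle+4m\varphi=q\,\zeta_0(\rho)\,\beta_\infty\cdot y,\qquad q=\rho^2+t,
\end{equation}
where $\beta_\infty=\lim\beta$. We show in Appendix \ref{app:model} that this forces $\beta_\infty=0$ and $\varphi=w\cdot y$ for some $w\in\R^k$.

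Suppose that the estimate fails, so that we may take $\|\psi\|_\infty+|\beta|=1$ and $\|G\|_\infty+|b|\to0$. The constraint passes to the limit and gives $w=0$. Hence $\beta\to0$ and $\psi\to0$ locally uniformly. Outside a large fixed ball $B_L(x)$, the zeroth order coefficient of $\mathcal L$ is at most $-\kappa/2$. By the maximum principle,
\[
\|\psi\|_\infty\le\sup_{B_L(x)}|\psi|+\frac2\kappa\|G+\beta\cdot\zeta\|_\infty\to0,
\]
a contradiction. This proves the estimate. Existence follows because the problem is Fredholm of index zero, and the last assertion follows from the first paragraph.
\end{proof}

\subsection{The family of bubbles}
A \emph{bubble} with parameters $(c,t)$ is an approximate bubble such that, for some $a\in\R^k$,
\begin{equation}\label{eq:bubble}
\cF(q)=4mt+a\cdot y,\qquad\int_\Omega y\,q^{-2m}=0 .
\end{equation}

\begin{prop}\label{prop:bubble}
For large $j$, in every frame and for every $(c,t)\in K$, there is a bubble $q$ with parameters $(c,t)$. Two sequences of bubbles with the same parameters eventually coincide. The pair $(q,a)$ depends smoothly on $(c,t)$, and the first and second derivatives of $\log q$ and $a$ with respect to $(c,t)$ are uniformly bounded. Moreover $a=o(1)$ and, on each fixed ball $B_L(x)$,
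\begin{equation}\label{eq:tangent}
\partial_{c_i}q=-2y_i+o(1),\qquad\partial_tq=1+o(1).
\end{equation}
\end{prop}

\begin{proof}
Let $q_0$ be an approximate bubble, and look for $q$ with $q^{-\alpha}=q_0^{-\alpha}(1+w)$ and $w|_{\partial\Omega}=0$. By \eqref{eq:semilinear}, the first equation in \eqref{eq:bubble} becomes
\begin{multline*}
q_0\Delta w-2\alpha\langle\nabla q_0,\nabla w\rangle+\alpha\Big(\kappa-\frac{\cF(q_0)}{q_0}\Big)(1+w)\\
-\alpha\kappa(1+w)^{m/\alpha}+\alpha\,\frac{4mt+a\cdot y}{q_0}\,(1+w)^{(m+1)/\alpha}=0 .
\end{multline*}
The functions $\cF(q_0)/q_0$, $1/q_0$ and $y/q_0$ are uniformly bounded. At $(w,a)=0$, the left-hand side is $o(1)$ in $L^\infty$, and so is the integral in \eqref{eq:bubble}. Up to an error $o(1)\|w\|_\infty$, the linearization of the system at this point is
\[
(w,a)\longmapsto\Big(\mathcal Lw+\alpha\,a\cdot\frac y{q_0},\ \frac{2m}\alpha\int_\Omega w\,y\,q_0^{-2m}\Big).
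\]
By Lemma \ref{lem:linear} with $\zeta=y/q_0$, it has a uniformly bounded inverse in the sup norms. The nonlinear terms contain no derivative of $w$. Their derivatives in $(w,a,c,t)$ of any fixed order are uniformly bounded for $\|w\|_\infty+|a|\le1/2$.

The contraction principle now gives a solution with $\|w\|_\infty+|a|=o(1)$, which is unique in a ball whose radius does not depend on $j$. By Lemma \ref{lem:approx}, any bubble with the same parameters eventually lies in this ball. The implicit function theorem gives the smooth dependence and the bounds on the derivatives. Finally, \eqref{eq:tangent} follows by interpolation from these bounds and the last line of \eqref{eq:approx}.
\end{proof}

Bubbles do not depend on the frame. Indeed, let $(x',\tau')$ be another frame such that $\tau'$ is comparable to $\tau$ and $\dist(x,x')\le C\tau$. By \eqref{eq:hyp}, $x'$ converges to a vertex of $Y$, hence to a point of $\R^k\times\{p'\}$. The map $U'$ of the new frame is therefore $U'=\mathsf A(U)$, where the affine map $\mathsf A$ satisfies
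\begin{equation}\label{eq:change}
\mathsf A(c)=\frac\tau{\tau'}\,O\big(c-U(x')\big)+o(1),\qquad O\in\mathrm O(k),\qquad|U(x')|=\frac{\dist(x,x')}\tau+o(1).
\end{equation}
A bubble with parameters $(c,t)$ satisfies \eqref{eq:approx} and \eqref{eq:bubble} in the new frame with parameters $(\mathsf A(c),(\tau/\tau')^2t)$. When these lie in $K$, it is the bubble of the new frame, by uniqueness. Thus the frames are charts of a single $(k+1)$-dimensional manifold of functions on $\Omega$, on which the unrescaled parameter $t$ is a well-defined function.

For a bubble we introduce the defects
\[
h:=\Delta q-2n,\qquad P:=|\nabla q|^2-4(q-t).
\]
Since $\cF(q)=qh-mP+4mt$, we have
\begin{equation}\label{eq:hP}
mP=qh-a\cdot y .
\end{equation}
By \eqref{eq:semilinear} and \eqref{eq:approx}, $|\Delta u|\le Cu/\bq$. Apply \eqref{eq:loggrad} on balls whose radius is a small multiple of $\bq^{1/2}$, and then use \eqref{eq:hP}. This gives
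\begin{equation}\label{eq:rough}
|\nabla q|\le Cq\,\bq^{-1/2},\qquad|h|\le Cq/\bq\qquad\text{on the support of }\chi .
\end{equation}
By Proposition \ref{prop:limit}(ii) and \eqref{eq:hP}, $h$ and $P$ converge weakly to $0$ on bounded sets.

\section{An almost isometric flow}

\subsection{The flow and our key estimate}
Tangent vectors to the manifold of bubbles are functions on $\Omega$ which vanish on $\partial\Omega$. We call them \emph{horizontal} if they are tangent to a level set of $t$. Fix a smooth function $\omega\ge0$ which equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$. For a horizontal vector $\varphi$ at $q$, set
\[
Q(\varphi):=\frac{t^{-1-n/2}}{c_*}\int\varphi^2\,\omega(q/t),\qquad c_*:=\frac{4\theta}n\int_{\R^n}|z|^2\omega(1+|z|^2)\di z .
\]
This quantity scales like a squared length. In a frame, the integrand is supported in a fixed ball $B_L(x)$, on which $\chi=1$. By \eqref{eq:tangent},
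\begin{equation}\label{eq:Q}
Q(w\cdot\partial_cq)=(1+o(1))\,|w|^2\qquad\text{for }w\in\R^k .
\end{equation}
Consider the function
\[
\Xi:=q+t-\tfrac14|\nabla q|^2=2t-\tfrac14P .
\]
Let $Z$ be the unique tangent vector at $q$ such that
\begin{equation}\label{eq:Z}
\mathrm dt(Z)=2t,\qquad\int(\Xi-Z)\,\varphi\,\omega(q/t)=0\quad\text{for all horizontal }\varphi .
\end{equation}
It is a smooth vector field which does not depend on the frame. We parametrize its integral curves by $s=\log\tau$, where $\tau^2$ is the unrescaled value of $t$, and we denote $\mathrm d/\mathrm ds$ by a dot. In a fixed frame, $Z=2t\,\partial_tq+\dot c\cdot\partial_cq$. The function $P$ tends weakly to $0$, and on $Y$ the integral of $y$ against a radial function vanishes. Hence \eqref{eq:tangent} and Proposition \ref{prop:bubble} give
\begin{equation}\label{eq:cdot}
\dot c=o(1),\qquad|Z|\le Cq\ \text{ on }\Omega,\qquad Z=2t+o(1)\ \text{ on bounded sets}.
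\end{equation}

\begin{prop}\label{prop:flow}
Let $x\in\Sigma$ and $[s_0,s_1]\subset[\log r_x,\log\tau_*]$. Let $q(s)$ be an integral curve of $Z$ such that, for every $s\in[s_0,s_1]$, the bubble $q(s)$ has $|c|\le4$ in the frame $(x,e^s)$. If $\varphi(s)$ is a horizontal vector transported by the flow along this curve, then
\[
Q(\varphi(s_1))=(1+o(1))\,Q(\varphi(s_0)),
\]
uniformly in $s_0$ and $s_1$.
\end{prop}

Before proving this proposition, we show how it implies Theorem \ref{th:key}.

\begin{proof}[Proof of Theorem \ref{th:key}]
For $x\in\Sigma$, let $q_x$ be the integral curve issued from the bubble with parameters $(0,1)$ in the frame $(x,r_x)$. By \eqref{eq:cdot} and \eqref{eq:change}, following it from the frame $(x,\tau)$ to the frame $(x,2\tau)$ replaces $|c|$ by $|c|/2+o(1)$. Hence $q_x$ is defined up to the scale $\tau_*$, and at every scale $\tau$ it has $c=o(1)$ in the frame $(x,\tau)$. Define
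\[
\Phi(x):=\tau_*\,c,
\]
where $c$ is the parameter of $q_x$ at the scale $\tau_*$, read in the frame $(o,\tau_*)$.

Let $x,x'\in\Sigma$, and set $d:=\dist(x,x')$ and $\tau_0:=d+r_x+r_{x'}$. Note that $\tau_0\le3\delta=o(\tau_*)$. Consider a horizontal path of length at most $2\tau_0$ which joins $q_x$ to $q_{x'}$ at some scale in $[\tau_0,\tau_*]$. We claim that it can be moved by the flow through all scales in $[\tau_0,\tau_*]$, and that its length changes by a factor $1+o(1)$. Indeed, as long as the path lies in $\{|c|\le4\}$ in the frames $(x,\tau)$, Proposition \ref{prop:flow} bounds its length by $(2+o(1))\tau_0$. It starts on $q_x$, so by \eqref{eq:Q} it lies in $\{|c|\le3\}$. The claim follows by continuity.

By \eqref{eq:change} and \eqref{eq:Q}, at the scale $\tau_0$ the bubbles $q_x$ and $q_{x'}$ are joined by a segment of length $d+o(\tau_0)$. Moving it to the scale $\tau_*$, we get
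\[
|\Phi(x)-\Phi(x')|\le d+o(\tau_0).
\]
In particular, the claim applies to the segment joining $q_x$ and $q_{x'}$ in the frame $(o,\tau_*)$. Moving it back to the scale $\tau_0$, we get $d\le|\Phi(x)-\Phi(x')|+o(\tau_0)$.
\end{proof}

\subsection{Three differential inequalities}
Consider an integral curve as in Proposition \ref{prop:flow}. At a given time we work in the frame $(x,\tau)$ with $\tau=e^s$, which we keep fixed when differentiating. Thus $t=1$ and $\dot t=2$. Set
\[
D:=\int\chi\,|h|\,q^{1-2m},\qquad\lambda:=|a| .
\]
On $\Omega\cap\{\chi\neq1\}$, the function $\bq$ is comparable to $\tau^{-2}$. Therefore
\begin{equation}\label{eq:tail}
|\nabla\chi|^2+|\Delta\chi|\le C/\bq,\qquad\int_{\Omega\cap\{\chi\ne1\}}\bq^{\,1-2m}\le C\tau .
\end{equation}
By \eqref{eq:rough}, \eqref{eq:cdot} and $q\ge C^{-1}\bq$, every integrand created below by the cut-off is bounded by $C\bq^{\,1-2m}$ and supported in this region, so it contributes $O(\tau)$. Differentiating \eqref{eq:bubble} gives
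\begin{equation}\label{eq:FZ}
\cF'Z=8m+\dot a\cdot y-a\cdot\dot c .
\end{equation}

The first lemma says that $\Xi$ is almost tangent to the manifold of bubbles.

\begin{lemma}\label{lem:normal}
For each fixed $L$,
\[
\int_{B_L(x)}\big(|P|+|\Xi-Z|\big)\le C(D+\lambda+\tau),\qquad|\dot a|\le C(D+\tau)+o(1)\lambda .
\]
\end{lemma}

\begin{proof}
The bound on $P$ follows from \eqref{eq:hP}. Let $S:=2\chi-Z$, which vanishes on $\partial\Omega$. We have
\[
\cF'(2\chi)=2\chi(h+4m)+2q\Delta\chi-4m\langle\nabla q,\nabla\chi\rangle=:8m+E,
\]
where $\int_\Omega|E|q^{-2m}\le C(D+\tau)$. By \eqref{eq:FZ},
\[
\cF'S=E-\dot a\cdot y+a\cdot\dot c .
\]
Apply Lemma \ref{lem:linear} with $\zeta_i:=-\frac12\,\omega(q)\,q^{2m}\,\partial_{c_i}q$. By symmetry of $\cF'$, its solution satisfies $\int S\,\mathcal L\psi\,q^{-2m}=\int\psi\,\cF'S\,q^{-2m}$, that is,
\begin{equation}\label{eq:dual}
\int_\Omega SG\,q^{-2m}+\dot a\cdot b=\int_\Omega\psi\,(E+a\cdot\dot c)\,q^{-2m}+\frac12\sum_i\beta_i\int S\,\partial_{c_i}q\;\omega(q).
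\end{equation}
Where $\chi=1$ we have $\Xi-Z=S-P/4$. Hence, by \eqref{eq:Z} and \eqref{eq:hP},
\[
\Big|\int S\,\partial_{c_i}q\;\omega(q)\Big|=\frac14\Big|\int P\,\partial_{c_i}q\;\omega(q)\Big|\le C(D+\lambda).
\]
Taking $b=0$ and $G=\operatorname{sign}S$ in \eqref{eq:dual} gives $\int_\Omega|S|q^{-2m}\le C(D+\lambda+\tau)$, and the first estimate follows. For the second one, take $G=0$ and $|b|=1$, and use that $\beta=o(1)$ and $\dot c=o(1)$.
\end{proof}

The second lemma says that $Z$ is almost a Killing field.

\begin{lemma}\label{lem:killing}
If $\varphi\ne0$ is horizontal and transported by the flow, then
\[
\Big|\frac{\mathrm d}{\mathrm ds}\log Q(\varphi)\Big|\le C(D+\lambda+\tau).
\]
\end{lemma}

\begin{proof}
We may assume that $\varphi=w\cdot\partial_cq$ with $|w|=1$ at the time considered. Write $\partial_w:=w\cdot\partial_c$ and $R:=\Xi-Z$. Then
\[
\dot\varphi=\partial_wZ=\partial_w\Xi-\partial_wR,\qquad\partial_w\Xi=\varphi-\tfrac12\langle\nabla q,\nabla\varphi\rangle .
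\]
With $\omega$ and $\omega'$ evaluated at $q$, we have
\[
c_*\frac{\mathrm d}{\mathrm ds}Q(\varphi)=\int\Big(-(n+2)\varphi^2\omega+2\varphi\dot\varphi\,\omega+\varphi^2\omega'\,(Z-2q)\Big).
\]
An integration by parts gives
\[
\int2\varphi\,\partial_w\Xi\;\omega=\int\varphi^2\Big(\big(2+n+\tfrac12h\big)\omega+\tfrac12|\nabla q|^2\omega'\Big).
\]
Since $\frac12|\nabla q|^2+\Xi-2q=\frac14P$, we obtain
\[
c_*\frac{\mathrm d}{\mathrm ds}Q(\varphi)=\int\varphi^2\Big(\tfrac12h\,\omega+\big(\tfrac14P-R\big)\omega'\Big)-2\int\varphi\,\partial_wR\;\omega .
\]
By \eqref{eq:Z}, $\int R\,\partial_wq\;\omega(q)=0$ for all $c$. Differentiating this identity in the direction $w$ yields
\[
\int\varphi\,\partial_wR\;\omega=-\int R\,\big(\partial_w^2q\;\omega+\varphi^2\omega'\big).
\]
By Proposition \ref{prop:bubble}, $\varphi$ and $\partial_w^2q$ are bounded on the support of $\omega(q)$. Lemma \ref{lem:normal} concludes the proof.
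\end{proof}

The third lemma is a monotonicity formula. Set $l:=2m-1$ and $I_i:=\int_\Omega q^{-i}$, and define the scale-invariant quantity
\[
V:=t^{\,l-n/2}\Big(4t\,I_{2m}-\frac\kappa l\,I_l\Big).
\]
By \eqref{eq:approx}, there is a constant $V_n$ depending only on $n$ such that every bubble satisfies
\begin{equation}\label{eq:V}
V=\theta\,V_n+o(1).
\end{equation}

\begin{lemma}\label{lem:monotone}
Let $\Gamma:=\int_\Omega\Ric_-\bq^{\,2-2m}$, computed in the frame $(x,\tau)$. Then
\[
D\le-\frac{2ml}{\alpha\kappa}\,\dot V+C(\Gamma+\tau)+o(1)\lambda .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} We bound the positive part of $h$. By \eqref{eq:bubble}, the function $\cF(q)$ is harmonic. Expanding $\Delta\cF(q)=0$ with Bochner's formula, and using $|\Hess q|^2=|\Hess q-2g|^2+4h+4n$, we find
\[
q\Delta h-2\alpha\langle\nabla q,\nabla h\rangle-\kappa h=2m\,|\Hess q-2g|^2-h^2+2m\Ric(\nabla q,\nabla q).
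\]
We have $h^2\le n|\Hess q-2g|^2$. By Kato's inequality, it follows that in the weak sense
\[
\dive\big(q^{-2\alpha}\nabla h_+\big)\ge\big(\kappa h_+-2m\Ric_-|\nabla q|^2\big)\,q^{1-2m}.
\]
Test this against $\chi$ and integrate by parts twice. Since $|\nabla q|^2q^{1-2m}\le C\bq^{\,2-2m}$ by \eqref{eq:rough}, we get
\begin{equation}\label{eq:hplus}
\int\chi\,h_+\,q^{1-2m}\le C(\Gamma+\tau).
\end{equation}

\textbf{Step 2.} We compute $\dot V$. By symmetry of $\cF'$,
\[
\int Z\,\cF'(\chi q)\,q^{-2m-1}=\int\chi\,\cF'Z\;q^{-2m}.
\]
We have $\cF'q=2\cF(q)-\kappa q=8m+2a\cdot y-\kappa q$. Together with \eqref{eq:FZ} and $\int_\Omega y\,q^{-2m}=0$, this gives
\[
\int_\Omega Z\,(8m+2a\cdot y-\kappa q)\,q^{-2m-1}=(8m-a\cdot\dot c)\,I_{2m}+O(\tau).
\]
By \eqref{eq:cdot}, both $\dot c$ and $\int_\Omega Z\,y\,q^{-2m-1}$ are $o(1)$. Since $\dot I_i=-i\int_\Omega Zq^{-i-1}$, we deduce that
\[
4\dot I_{2m}-\frac\kappa l\,\dot I_l=-8m\,I_{2m}+o(1)\lambda+O(\tau).
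\]
As $\dot t=2$ and $4(2l-n)+8-8m=2\kappa$, it follows that
\begin{equation}\label{eq:Vdot}
\dot V=\kappa\Big(2I_{2m}-\frac{2l-n}l\,I_l\Big)+o(1)\lambda+O(\tau).
\end{equation}

\textbf{Step 3.} We compute $J:=\int\chi\,h\,q^{-l}$. Integrating by parts,
\[
\int\chi\,(h+2n)\,q^{-l}=l\int\chi\,|\nabla q|^2q^{-2m}+O(\tau).
\]
By \eqref{eq:hP}, $|\nabla q|^2=(qh-a\cdot y)/m+4q-4$. Using $\int_\Omega y\,q^{-2m}=0$ again, we obtain
\[
\frac\alpha m\,J=2l\Big(2I_{2m}-\frac{2l-n}l\,I_l\Big)+O(\tau).
\]
By \eqref{eq:Vdot}, $J=\frac{2ml}{\alpha\kappa}\dot V+o(1)\lambda+O(\tau)$. The lemma follows from \eqref{eq:hplus}, because $|h|=2h_+-h$.
\end{proof}

\subsection{Summing over the scales}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
All integrals in $s$ are taken over $[s_0,s_1]$. We have $\int\tau\di s\le\tau_*=o(1)$. Decomposing $\Omega$ into dyadic annuli around $x$, we get, with unrescaled radii,
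\[
\Gamma\le C\sum_{i\ge0,\ 2^i\tau\le4}2^{-i(4m-2-n)}\varrho(x,2^i\tau).
\]
Hence $\int\Gamma\di s\le C\kato_{16}(M)=o(1)$ by \eqref{eq:katosum}. Lemma \ref{lem:monotone} and \eqref{eq:V} then give
\begin{equation}\label{eq:sumD}
\int D\di s\le o(1)+o(1)\int\lambda\di s .
\end{equation}

It remains to control $\lambda$. For $w\in\cU$, write $\tau^{-2}w=\mathrm{const}+b\cdot U$ in the frame $(x,\tau)$, and set $|w|_\tau:=|b|$. This seminorm is comparable to $\tau^{-2}A_w(\tau)$. By \eqref{eq:growth},
\[
|w|_\tau\le C\,(\tau'/\tau)^{1/2}\,|w|_{\tau'}\qquad\text{for }r_x\le\tau'\le\tau .
\]
Let $\Lambda(s)\in\cU$ be the unrescaled function $\cF(q(s))$. Then $|\Lambda(s)|_{e^s}=\lambda$ and $|\dot\Lambda(s)|_{e^s}=|\dot a|$. Writing $\Lambda(s)=\Lambda(s_0)+\int_{s_0}^s\dot\Lambda$, we find
\[
\lambda(s)\le Ce^{-(s-s_0)/2}\lambda(s_0)+C\int_{s_0}^se^{-(s-s')/2}\,|\dot a|(s')\di s' .
\]
We integrate in $s$ and use $\lambda(s_0)=o(1)$ and Lemma \ref{lem:normal}:
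\begin{equation}\label{eq:sumlambda}
\int\lambda\di s\le o(1)+C\int D\di s+o(1)\int\lambda\di s .
\end{equation}
These integrals are finite, so \eqref{eq:sumD} and \eqref{eq:sumlambda} imply $\int(D+\lambda)\di s=o(1)$. The proposition follows from Lemma \ref{lem:killing}.
\end{proof}

\section{Regularity of non-collapsed Kato limits}

\subsection{Bi-Lipschitz charts}

\begin{proof}[Proof of Theorem \ref{th:chart}]
We may take $r=1$. Consider $(M_j,x_j)$ satisfying the assumptions with $\delta_j\to0$. A limit $(Y,x)$ of this vanishing sequence has $\cH^n(B_1(x))\ge\omega_n$. By the Bishop--Gromov inequality, its tangent cone at $x$ is $\R^n$, so that $\cN(x,t)\to0$ as $t\to0$.

Let $z_j\in B_{\delta_j}(x_j)$ and $r_j\to0$. For fixed $s,t>0$, Lemma \ref{lem:entropy} and Proposition \ref{prop:limit}(i) give
\[
\cN(x,t)-o(1)\le\cN(z_j,sr_j^2)\le o(1).
\]
Hence every limit of $(M_j)_{z_j,r_j}$ has zero entropy at its base point. It is a cone of density $1$, that is, $\R^n$.

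Divide distances by $\sqrt{\delta_j}$. For large $j$, Theorem \ref{th:key} applies to the set $\Sigma$ given by the original ball $B_{\delta_j}(x_j)$, with $k=n$, $\theta=1$, and radii $r_x$ as small as we wish. Normalize $\Phi(x_j)=0$ and let the radii tend to $0$. A pointwise cluster point of the maps $\Phi$ is a bi-Lipschitz embedding, with constant as close to $1$ as we wish. It is open by invariance of domain, and its continuous extension maps the boundary of $B_{\delta_j}(x_j)$ outside the Euclidean ball of radius $\delta_j/(1+\eps)$. The image therefore contains this ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:reg}]
At a regular point $x$ we have $\vartheta(x)=1$ by \eqref{eq:density}. Choose $r$ such that $f(r^2)\le\delta$ and $\mu(B_r(x))>(1-\delta)\omega_nr^n$, where $\delta$ is given by Theorem \ref{th:chart}. That theorem applies to the approximating manifolds at points converging to $x$. By the Arzel\`a--Ascoli theorem, the charts subconverge to a $(1+\eps)$-bi-Lipschitz embedding $\Phi$ of $B_{\delta r}(x)$, whose image contains a Euclidean ball centered at $\Phi(x)$. The preimage of this ball is the required neighbourhood.
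\end{proof}

\subsection{The singular strata}
After dividing $\delta$ by $2$, Theorem \ref{th:key} also holds on $X$ at any scale $\rho$ such that $f(\rho^2)\le\delta$. For a finite set $\Sigma$, this follows by applying it to the approximating manifolds, since only a compact range of scales is involved. The general case follows by compactness. We write $\delta_X(\eps,\eta,v)$ for this smaller constant.

\begin{proof}[Proof of Theorem \ref{th:strata}]
The tangent cones at a point form a compact set. Hence, for each $x\in\cS^k$, there are rational $\eta,v\in(0,1)$ such that all of them have density at least $v$ and $\gamma_{k+1}\ge1+\eta$. We may therefore fix $\eta$ and $v$ and consider only such points. Set
\[
\mathsf e(x,r):=\mathbf D\big(X_{x,r},\cC_k(\eta,v)\big).
\]
Then $x\in X_k$ if and only if $\mathsf e(x,r)\to0$ as $r\to0$.

(i) Let $\delta:=\delta_X(\eps,\eta,v)$. By \eqref{eq:density}, our subset of $X_k$ is a countable union of sets $\Sigma$ with the following property. There are $\theta$ and $\rho$, with $f(\rho^2)\le\delta$, such that $\Sigma$ has diameter at most $\delta\rho$ and \eqref{eq:hyp} holds for all $x\in\Sigma$ and $r\le\rho$. We apply Theorem \ref{th:key} to each $\Sigma$ and let the radii $r_x$ tend to $0$. Since $\eps$ is arbitrary, this proves (i).

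(ii) Fix $\delta$ with $2\delta\le\delta_X(\frac1{20},\eta,v)$. It suffices to show that the points with $\limsup_{r\to0}\mathsf e(x,r)>\delta$ form an $\cH^k$-null set. Let $\delta'>0$ be a small number, chosen below. After a further countable decomposition, we may consider a set $E$ of such points for which there are $\theta$ and $r_1$, with $f(r_1^2)\le\delta$, such that for all $x\in E$ and $r\le r_1$:
\begin{itemize}
\item $|\mu(B_r(x))/(\omega_nr^n)-\theta|\le\delta$;
\item $X_{x,r}$ is $\delta'$-close to a cone of density at least $v$ with $\gamma_{k+1}\ge1+\eta$.
\end{itemize}
We claim that, for $x_0\in E$ and $\rho\le r_1$, the set $E\cap B_{\delta\rho}(x_0)$ is covered by balls $B_{\delta\rho_i}(z_i)$ with $z_i\in E$ and $\sum\rho_i^k\le\rho^k/2$. Iterating the claim gives $\cH^k(E)=0$.

For $x\in E\cap B_{\delta\rho}(x_0)$, let $r_x>0$ be the largest $r\le\rho$ such that $\mathsf e(x,r)\ge\delta$. We first find points $x_i$ of this set such that the balls $B_{r_i}(x_i)$, with $r_i:=r_{x_i}$, cover it and
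\begin{equation}\label{eq:packing}
\sum_ir_i^k\le C(n)\rho^k .
\end{equation}
If some $r_x$ is at least $2\delta\rho$, one ball is enough. Otherwise, Vitali's lemma gives a cover for which the balls $B_{r_i/5}(x_i)$ are disjoint. Theorem \ref{th:key} applies to $\{x_i\}$ at the scale $\rho$, and gives
\[
|\Phi(x_i)-\Phi(x_{i'})|\ge\tfrac1{10}(r_i+r_{i'})\qquad\text{for }i\neq i' .
\]
The Euclidean balls of radii $r_i/10$ around the points $\Phi(x_i)$ are thus disjoint, and they lie in a ball of radius $C\rho$. This proves \eqref{eq:packing}.

Next, fix $\sigma\in(0,\delta)$. If $\delta'$ is small enough, depending on $n,\sigma,\delta,\eta,v$, then each $E\cap B_{r_i}(x_i)$ is covered by $C(n)\sigma^{1-k}$ balls of radius $\sigma r_i$ centered in $E$. Indeed, as $\delta'\to0$ the spaces $X_{x_i,r_i}$ subconverge to a cone of density at least $v$ with $\gamma_{k+1}\ge1+\eta$. This cone is not in $\cC_k(\eta,v)$, because $\mathsf e(x_i,r_i)\ge\delta$. Its Euclidean factor thus has dimension at most $k-1$. The points of $E$ converge to vertices, which lie in this factor.

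Write the radii of the new balls as $\delta\rho_i$. By \eqref{eq:packing}, $\sum\rho_i^k\le C(n)\,\sigma\,\delta^{-k}\rho^k$. Choosing first $\sigma$ and then $\delta'$ proves the claim.
\end{proof}

\appendix

\section{Convergence of the volume}\label{app:vol}

We prove Proposition \ref{prop:limit}(iv) by a degree argument, following \cite{C97} and \cite[Section 7]{CMT1}.

By Lemma \ref{lem:entropy} and the Bishop--Gromov inequality, $\mu$ is locally Ahlfors $n$-regular. Hence $Y$ is $n$-rectifiable \cite{MN} and $\mu=\theta\,\cH^n$ for a positive function $\theta$. Moreover, at almost every point $z$ the spaces $Y_{z,r}$ converge to $(\R^n,\theta(z)\cH^n)$, see \cite{MN,Kir}. This tangent space is again the limit of a vanishing sequence. We may therefore assume that $Y=\R^n$ and that $\theta$ is constant. The entropy of $Y$ is $\log\theta$, so that $\theta\le1$ by Lemma \ref{lem:entropy}.

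Let $u_j:B_{20}(x_j)\to\R^n$ be harmonic maps converging to the identity, uniformly and in energy. Their gradients are locally bounded, and their Gram matrices converge to the identity in $L^1$. Let $\chi$ be a good cut-off function for $B_{10}(x_j)$. By Bochner's formula and \eqref{eq:katosum},
\[
\int\chi\,|\Hess u_j|^2\le\frac12\int\Delta\chi\,\big(|\nabla u_j|^2-n\big)+C\int_{B_{10}(x_j)}\Ric_-\ \longrightarrow0 .
\]
The orientation cover of $M_j$ has the same Kato constant, so it satisfies the doubling and Poincar\'e inequalities. On this cover, the Jacobian $J$ of $u_j$ satisfies $|\nabla J|\le C|\Hess u_j|$, and $J^2\to1$ in $L^1$. Along a subsequence, $J$ thus tends in $L^1$ to a constant $\pm1$ on the ball of radius $5$ around a lift of $x_j$. The deck transformation changes the sign of $J$, so the two lifts of $x_j$ are eventually at distance more than $4$. Hence $B_2(x_j)$ is orientable.

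The map $u_j:B_2(x_j)\to\R^n$ is proper over the unit ball, so it has a degree $d_j\in\mathbb Z$ there. For a smooth function $\xi$ supported in this ball with $\int\xi=1$,
\[
d_j=\int_{B_2(x_j)}\xi(u_j)\,J\ \longrightarrow\ \pm\theta .
\]
Thus $\theta$ is a positive integer, and $\theta=1$.

\section{The linearized equation on a cone}\label{app:model}

Let $\varphi$ solve \eqref{eq:model} with $|\varphi|\le Cq$. We show that $\beta_\infty=0$ and that $\varphi$ is a linear function of $y$. By scaling, we may take $t=1$.

Expand $\varphi$ in eigenfunctions of the cross-section. Each component has the form $b(\rho)\,w$, where $w$ is a homogeneous harmonic function of degree $\gamma\in\{0\}\cup[1,\infty)$, and $\rho^\gamma|b|\le C(1+\rho^2)$. For $\gamma=1$ we take $w=y_i$. The equation becomes
\[
\big(\rho^{\,n-1+2\gamma}q^{-2m}\,b'\big)'=\rho^{\,n-1+2\gamma}q^{-2m-1}\big(4m(\gamma-1)\,b+\beta_w\,q\,\zeta_0\big),
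\]
where $\beta_w$ is the $i$-th component of $\beta_\infty$ if $w=y_i$, and $\beta_w=0$ otherwise. Since $\rho^\gamma b$ is bounded near $0$, the function $b$ is the solution which is regular at $0$.

\emph{Case $\gamma>1$.} If $b\neq0$, we may assume that $b(0)>0$. Then $b$ is increasing, and $b'\ge C^{-1}\rho^{\,4m+1-n-2\gamma}$ for $\rho\ge1$. If $\gamma>2$, the first fact contradicts the growth bound. If $\gamma\le2$, the second one gives $\rho^\gamma b\ge C^{-1}\rho^{\,4m-n}$ for large $\rho$, which contradicts it too. Hence $b=0$.

\emph{Case $\gamma=1$.} If $\beta_w\ne0$, then $b'$ has constant sign and $|b'|\ge C^{-1}\rho^{\,4m-n-1}$ for large $\rho$, which is impossible. Hence $\beta_w=0$ and $b$ is constant.

\emph{Case $\gamma=0$.} In the variable $z=-\rho^2$, the equation is hypergeometric:
\[
z(1-z)\,b_{zz}+\Big(\frac n2-\Big(\frac n2-2m\Big)z\Big)b_z-m\,b=0 .
\]
Thus $b=b(0)\,{}_2F_1(-\frac{\sigma_-}2,-\frac{\sigma_+}2;\frac n2;-\rho^2)$, where $\sigma_-<\sigma_+$ are the roots of $\sigma(\sigma+n-2)-4m(\sigma-1)$. This polynomial is positive at $1$ and negative at $2$, so that $1<\sigma_-<2<\sigma_+$. By the connection formula at infinity, with $\boldsymbol\Gamma$ denoting Euler's function,
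\[
\lim_{\rho\to\infty}\rho^{-\sigma_+}\,b=b(0)\,\frac{\boldsymbol\Gamma(\frac n2)\,\boldsymbol\Gamma(\frac{\sigma_+-\sigma_-}2)}{\boldsymbol\Gamma(-\frac{\sigma_-}2)\,\boldsymbol\Gamma(\frac{n+\sigma_+}2)} .
\]
The fraction is non-zero because $\sigma_-/2$ is not an integer. The growth bound forces $b(0)=0$, and hence $b=0$.

\end{document}
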